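\documentclass[a4paper,twoside]{article}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{b^{(2)}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The strong Atiyah conjecture for closed $4$-manifolds with sofic fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the strong Atiyah conjecture for the universal coverings of all closed $4$-manifolds and finite $2$-complexes whose fundamental group is sofic and has finite subgroups of bounded order. In particular, their $L^2$-Betti numbers are integers if the group is torsion-free and residually finite.

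Algebraically, this is a statement about the first $L^2$-Betti number of a finitely presented group. We show that, when positive, this number is minus the Euler characteristic of a relatively hyperbolic structure on the group. The peripheral subgroups have vanishing first $L^2$-Betti number and account for all the higher ones.

The proof builds this structure from the level sets of functions of finite energy on the Cayley graph.
\end{abstract}

\noindent 2020 Mathematics Subject Classification 20F65 (primary), 20F67, 20J05, 31C20, 57K40 (secondary).

\section{Introduction}

Atiyah asked whether $L^2$-Betti numbers can be irrational \cite{At}. They can: Austin \cite{Au} proved this for normal coverings, and Grabowski \cite{Gr} and Pichot, Schick and \.Zuk \cite{PSZ} proved it for universal coverings of closed manifolds. Their groups contain arbitrarily large finite subgroups. If the orders of the finite subgroups of $G$ are bounded, let $\lcm(G)$ be their least common multiple. The strong Atiyah conjecture then predicts values in $\lcm(G)^{-1}\Z$, see \cite[Chapter 10]{Lu}.

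For universal coverings, the nature of the problem depends on the dimension.
\begin{itemize}
\item In high dimensions, every matrix over the integral group ring of a finitely presented group can be built into a manifold. The examples of \cite{PSZ} arise in this way and have dimension $7$.
\item In dimension at most $3$ the fundamental groups are very special, and the $L^2$-Betti numbers are known \cite{LL}.
\item In dimension $4$ every finitely presented group $G$ occurs, but one cannot choose the matrix. By Poincar\'e duality, the Euler characteristic and $\bb_1(G)$ determine everything if $G$ is infinite.
\end{itemize}
So the four-dimensional problem concerns the first $L^2$-Betti numbers of finitely presented groups. For finitely generated groups these take uncountably many values; see the introduction of \cite{FS}, and \cite[Question 4]{Gr} for the question under finiteness conditions.

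Our main result, Theorem \ref{main}, says that
\[
\bb_1(G)\in\frac1{\lcm(G)}\,\Z
\]
\emph{for every finitely presented sofic group $G$ with $\lcm(G)<\infty$.} The strong Atiyah conjecture for closed $4$-manifolds and finite $2$-complexes with such a fundamental group follows. One special case can be stated without any analysis. If $G$ is finitely presented and torsion-free, and $G_1\ge G_2\ge\cdots$ are normal subgroups of finite index with trivial intersection, then
\[
\lim_i\ \dim_{\mathbb Q} H_1(G_i;\mathbb Q)/[G:G_i]\quad\text{is an integer.}
\]

We also find what is being counted. If $\bb_1(G)>0$ in the main result, then $G$ is hyperbolic relative to a finite family $\PP$ of subgroups $P$ with $\bb_1(P)=0$, and
\[
\bb_1(G)=-\chi(G,\PP),\qquad \bb_k(G)=\sum_{P\in\PP}\bb_k(P)\quad(k\ge2).
\]

Here is the plan. Electrical potentials define a compactification of $G$, on which $G$ acts as a convergence group (Section \ref{s:bd}). By a theorem of Gerasimov \cite{Ge}, this action is geometrically finite unless some unit currents are spread so thinly that no edge carries much of them. We show that the loops formed by such currents can be coned off at an arbitrarily small loss of von Neumann dimension. In a suitable norm, they can be traversed in very short steps between very few points (Sections \ref{s:cross}--\ref{s:vol}). In a sofic approximation they therefore span a lattice of tiny covolume, and this forces the lattice to have small rank (Sections \ref{s:fin} and \ref{s:pass}). After a second coning the action is geometrically finite (Section \ref{s:close}). Its relative $L^2$-homology lies in degree one, so that its dimension is an Euler characteristic up to sign (Section \ref{s:calc}).

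Earlier positive results treat all matrices over the group ring, but require structure on the group. They include Linnell's class \cite{Li}, virtually compact special groups \cite{Sc}, locally indicable groups \cite{JL} and, very recently, torsion-free subgroups of hyperbolic groups \cite{BMM}. For aspherical $4$-manifolds, integrality follows from the recent proof of the Singer conjecture in dimension four \cite{Op}.

Several of our tools are borrowed. Connectedness of minimal cuts in finitely presented groups goes back to Babson and Benjamini \cite{BB}. The exploration martingale in Section \ref{s:norm} is that of Lupu and Werner \cite{LW}. Section \ref{s:fin} combines L\"uck's use of integral determinants \cite{Lu94} with the canonical filtration of a lattice \cite{Gy}. Boundary quotients defined by $\ell^p$-cohomology were studied for hyperbolic groups by Bourdon and Kleiner \cite{BK}, and Section \ref{s:calc} adapts the idea of Bourdon's vanishing theorem \cite{Bo}.

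\section{Preliminaries}

Until the last section, $G$ is an infinite finitely presented group and $X$ is its Cayley graph, with a free action on oriented edges. We write $|x,y|$ for the word metric and $B(x,k)$ for its balls. Coefficients are real, and $\tau$ is the von Neumann trace. The letter $C$ denotes constants depending only on the graph under consideration.

\begin{definition}
A \emph{hull system} is an oriented graph $\Theta$ with a free cocompact $G$-action and an equivariant map $\iota$ from its vertices to $G$. Its components are called \emph{hulls}. The \emph{network} $\G=X(\Theta)$ is obtained from $X$ by adding one \emph{cone vertex} for each infinite hull, with an edge to $\iota(v)$ for every vertex $v$ of that hull. We allow $\Theta=\emptyset$.

For each edge $vv'$ of an infinite hull choose, equivariantly, a path in $X$ from $\iota(v)$ to $\iota(v')$, and close it up with two cone edges. These loops and the relator loops are the \emph{cells} of $\G$.
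\end{definition}

The cells generate all cycles and fall into finitely many orbits. Every edge lies in boundedly many cells.

View $\G$ as a metric graph with edges of length one, and let $E$ be its set of edges. Let $D(\G)$ be the space of continuous functions, absolutely continuous on each edge, with $\|F\|^2=\int|F'|^2<\infty$. Modulo constants it is a Hilbert space. Let $K(\G)$ be the subspace of functions which are linear on edges. The coboundary $F\mapsto dF$ identifies it with the orthogonal complement of the cells in $\ell^2(E)$. In particular
\[
\dim_GK(X)=1+\bb_1(G).
\]
Let $\HH(\G)$ be the affine Hilbert space of functionals $F\mapsto F(1)+\langle\phi,dF\rangle$ on $K(\G)$, with $\phi\in\ell^2(E)$. We write this functional as $1+\phi$, and regard vertices as points of $\HH(\G)$ by evaluation. Restricting functionals from $D(\G)$ to $K(\G)$ does not increase their distance.

Let $F^*(e)$ be the total variation of $F$ on $e$ plus that on all cells through $e$. Then $\|F^*\|_{\ell^2}\le C\|F\|$. For an interval $J$, let $F_J$ be the truncation of $F$ to values in $J$.

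The \emph{potential} $u_{pq}$ with \emph{poles} at the vertices $p,q$ is defined by
\[
\langle u_{pq},F\rangle=F(q)-F(p),\qquad u_{pq}(p)=0.
\]
It lies in $K(\G)$, and $u_{ap}(q)=u_{aq}(p)$. For an edge $e$ from $e^-$ to $e^+$ put $u_e=u_{e^-e^+}$. Level sets are always taken at levels which are not values at vertices.

\begin{lemma}\label{basic}
Let $u=u_{pq}$ and $\Sigma_t=u^{-1}(t)$.
\begin{enumerate}
\item The sets $\{u>t\}$ and $\{u<t\}$, if non-empty, are connected and contain $q$ and $p$, respectively.
\item Call two points of $\Sigma_t$ neighbours if their edges lie in a common cell. Then $\Sigma_t$ is a connected graph. Hence $\osc(F;\Sigma_t)\le\sum_{e\cap\Sigma_t\neq\emptyset}F^*(e)$, and
\begin{equation}\label{LA}
\int_J\osc(F;\Sigma_t)\,dt\le\langle|du_J|,F^*\rangle\le C\sqrt{|J|}\,\|F\|.
\end{equation}
\item For $0\le t\le u(q)$ put $\mu_t(F)=F(p)+\langle u\wedge t,F\rangle$. Then $\|\mu_s-\mu_t\|^2=|s-t|$ on $D(\G)$. For each $F$ and almost all $t$ we have $\mu_t(F)=\sum_{v\in\Sigma_t}|u'(v)|F(v)$, and the weights sum to one. In particular $|du|\le1$.
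\end{enumerate}
\end{lemma}

\begin{proof}
The function $u$ maximizes $2(F(q)-F(p))-\|F\|^2$. Replacing it by $t$ on a component of $\{u>t\}$ without $q$, or of $\{u<t\}$ without $p$, would increase this quantity. This gives (1).

Suppose $\Sigma_t$ splits into two non-empty parts with no neighbours across. Every cell, hence every cycle, meets each part an even number of times. But by (1) some cycle meets each part exactly once. This gives connectedness. Since $\|u_J\|^2=\langle u_J,u\rangle\le|J|$, we obtain (2), and the same identity gives the first claim in (3).

For bounded $F$ and $\chi$, test $u$ against $F\cdot\int_u^{u(q)}\chi(t)\,dt$. The result is the formula in (3) integrated against $\chi$. General $F$ are handled by truncation and (2).
\end{proof}

We call $\mu_t$ a \emph{level measure}. Part (1) implies the \emph{maximum principle}: if both poles of a potential lie on one side of $\Sigma_t$, then its values on the other side lie between its infimum and supremum on $\Sigma_t$.

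\section{The boundary of a network}\label{s:bd}

Choose weights $c_e>0$ with sum one, and let $\overline\G$ be the completion of the vertex set in the pseudo-metric
\[
d(p,q)=\sum_ec_e|u_e(q)-u_e(p)|=\sum_ec_e|du_{pq}(e)|.
\]
This is a compact $G$-space to which all potentials extend continuously. For $x\in G$ put $d_x(\xi,\eta)=d(x^{-1}\xi,x^{-1}\eta)$.

A unit current leaving $x$ is large on some edge at $x$. So there is $\eps_0>0$ with $d_x(x,\xi)\ge\eps_0$ for all $\xi\ne x$. Put $\partial\G=\overline\G\setminus G$. As currents are square summable, $d_x(p,q)\to0$ as $x\to\infty$, for any fixed vertices $p,q$. In particular a cone vertex is the limit of its neighbours. Its image in $\partial\G$ is called a \emph{cone point}.

\begin{lemma}\label{conv}
For every $\alpha>0$ there is $\ell(\alpha)$ such that, whenever $|x,x'|\ge\ell(\alpha)$ and $\xi\in\overline\G$,
\[
d_x(\xi,x')<\alpha\quad\text{or}\quad d_{x'}(\xi,x)<\alpha.
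\]
Thus if $g_n\to\xi\in\partial\G$ and $g_n^{-1}\to\eta$, then $g_n$ converges to $\xi$ locally uniformly on $\overline\G\setminus\{\eta\}$: the action is a convergence action.
\end{lemma}

\begin{proof}
Suppose the alternative fails along a sequence with $|x,x'|\to\infty$. We find vertices $\xi$ and potentials $f=u_e$, $g=u_{e'}$, with $x^{-1}e$ and $x'^{-1}e'$ in a fixed finite set, such that $|f(\xi)-f(x')|$ and $|g(\xi)-g(x)|$ exceed $\alpha/2$. Square summability gives
\[
f(e'^\pm)-f(x')\to0,\qquad g(e^\pm)-g(x)\to0,\qquad\langle|df|,g^*\rangle\to0.
\]
The levels of $f$ in an interval of length $\alpha/4$ separate $\xi$ and one endpoint of $e$ from both poles of $g$. By \eqref{LA}, $g$ has oscillation $o(1)$ on one of them. The maximum principle gives $g(\xi)-g(x)\to0$, a contradiction.
\end{proof}

\begin{lemma}\label{paths}
If $p_n,q_n\in G$ both converge to $\xi$, then they are joined by edge paths $\gamma_n$ in $\G$ whose vertices converge uniformly to $\xi$.
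\end{lemma}

\begin{proof}
Put $u=u_{p_nq_n}$. Then $du\to0$ on each edge. Fix $f=u_e$, let $s=u(e^-)$, and let $E_n$ consist of the edges which meet $\{|u-s|\le3\}$. The restrictions of $du$ to $E_n$ are bounded in $\ell^2$, so $\sum_{E_n}|du|f^*\to0$. By \eqref{LA} and the maximum principle, $f$ has oscillation $o(1)$ on each of $\{u\ge s+3\}$ and $\{u\le s-3\}$.

The current $du$ is the projection of a path to $K(\G)$, hence a norm limit of finitely supported unit flows from $p_n$ to $q_n$. Take such a flow within $1/n$ of $du$ and decompose it into paths and cycles. This gives a random path along which the expected variation of $f$ on $E_n$ tends to zero. So the expected oscillation of $f$ on this path tends to zero. This holds for every $e$, and a diagonal choice finishes the proof.
\end{proof}

\section{Crossings of level sets}\label{s:cross}

In this and the next two sections the network is $X$, and $0<w<1$. We say that $h'$ \emph{crosses} $h$ at level $t$ if on $h^{-1}(t)$ it takes both a value $\ge t$ and a value $\le t-w$.

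\begin{lemma}\label{cross}
There is $M=M(w)$ with the following property. For $j=1,2,3$, let $J^j$ be an interval of length at most $3$ and let $h^j_1,\dots,h^j_M$ be potentials plus constants. Then there are $k\ne l$ such that, for each $j$, every subinterval of $J^j$ of length $w$ contains a set of positive measure of levels where $h_l^j$ does not cross $h_k^j$, and likewise with $k,l$ exchanged.
\end{lemma}

\begin{proof}
Let $H^j_k$ be the truncation of $h^j_k$ to the $w$-neighbourhood of $J^j$. Define measures on edges by $m_k(e)=\sum_j(H_k^j)^*(e)^2$. Their masses are at most $C$. Let $E_{kl}$ be the set of edges on which $\sup|H^j_k-H^j_l|\ge w/2$ for some $j$.

Suppose $h^j_l$ crosses $h^j_k$ at $t\in J^j$. Follow a simple chain of neighbours in that level set from a point with $H_l^j\le t-w$ until $H_l^j$ first exceeds $t-w/2$. The earlier points lie on edges of $E_{kl}$, and $(H_l^j)^*$ sums to at least $w/2$ over these edges. If the conclusion fails for $k,l$, integration over $t$ gives $\sum_{E_{kl}}\sqrt{m_km_l}\ge w^2/2$. By Cauchy--Schwarz,
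\begin{equation}\label{overlap}
\sum_{E_{kl}}\min(m_k,m_l)\ge\beta
\end{equation}
for some $\beta=\beta(w)>0$.

\emph{Claim.} For every $\beta'>0$ there is $c>0$ such that, given $i$, every set of indices has a subset of proportion at least $c$ all of whose pairs satisfy $m_i(E_{kl})\le\beta'$.

Let $\nu=\int\mu_t\,dt$ be the energy measure of one of the three functions with index $i$, and fix $j$. Divide the range of $t$ into $N$ equal intervals. In each choose a level $\Sigma$ where the average over $k$ of $\sum_{e\cap\Sigma\ne\emptyset}(H_k^j)^*(e)$ is at most $CN^2$. (If the range has length less than $1/N$, then $\nu$ has mass less than $1/N$ and there is nothing to do.) For half of the indices all $N$ sums are at most $2CN^3$.

In each chosen level set take a finite subtree carrying all but $1/N$ of the level measure, and order it by depth-first search. Along this order our functions have bounded variation. Such functions form a totally bounded family in $L^1$, with bounds independent of the measure. So a proportion of the indices, depending only on $N$, gives functions at mutual $L^1$-distance $O(1/N)$ on each chosen level. Applying Lemma \ref{basic}(3) to $|H_k^j-H_l^j|$, their distance in $L^1(\nu)$ is $O(N^{-1/2})$. Do this for all $j$ and all three measures $\nu$. Given $\theta>0$, we can also arrange by pigeonholing that none of the at most $C/\theta$ edges with $m_i>\theta$ belongs to $E_{kl}$.

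Now let $e\in E_{kl}$, on account of $F=H_k^j-H_l^j$. Either $F^*(e)\ge w/4$, or $|F|\ge w/4$ on $e$ and all cells through it. There are at most $C/w^2$ edges of the first kind, each of $m_i$-mass at most $\theta$. Those of the second kind have total $m_i$-mass $O(N^{-1/2}/w)$. This proves the claim.

Choose $L$ with $C/(L-1)<\beta/2$, and put $\beta'=\beta/2L$. If $M$ is large, repeated use of the claim gives indices, renamed $1,\dots,L$, with $m_i(E_{kl})\le\beta'$ for $i<k<l$. On every edge,
\[
\sum_{k<L}\bigl(\min(m_k,m_L)-\max_{i<k}m_i\bigr)^+\le m_L .
\]
So one of the summands has mass less than $\beta/2$. For that $k$ and $l=L$, inequality \eqref{overlap} fails.
\end{proof}

For vertices $a,p,q$ put $c(a;p,q)=u_{ap}(q)$. This is the Gromov product at $a$ for the resistance metric. Let $y(a;p,q)$ be the level measure of $u_{pq}$ at the level $u_{pq}(a)$.

\begin{proposition}\label{count}
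Fix vertices $a,a'$ and $c\ge0$. Among any $M$ pairs $(p_k,q_k)$ with
\[
c\le c(a;p_k,q_k)\le c+w,\qquad u_{ap_k}(a')\ge c-w,
\]
there are two whose functionals $y(a;p_k,q_k)$ have distance less than $5\sqrt w$ on $D(X)$.
\end{proposition}

\begin{proof}
Put $f_k=u_{ap_k}$, $g_k=u_{aq_k}$ and $u_k=g_k-f_k$. Then $u_k$ is $u_{p_kq_k}$ plus a constant. The functional $y(a;p_k,q_k)-a$ is represented by $y_k=f_k\wedge g_k$. Writing $y_k=f_k-u_k^-=g_k-u_k^+$, we find $\|y_k\|^2=\langle f_k,g_k\rangle\le c+w$. Choose $k,l$ by Lemma \ref{cross}, using the interval $[c-4w,c-w]$ for the $f$'s and the $g$'s, and $[0,w]$ for the $u$'s.

We first make an observation about $h=u_{az}$ and $h'=u_{az'}$. Suppose both exceed $t$ at some vertex, and $h'$ does not cross $h$ at the generic level $t$. Then $h'\ge t-w$ on $\{h>t\}$. To see this we may assume $t>0$. The function $h'$ takes a value $\ge t$ on $h^{-1}(t)$: if $h(z')>t$, then its mean there is $(h\wedge t)(z')=t$, and otherwise the connected set $\{h'>t\}$ meets $h^{-1}(t)$. So $h'>t-w$ on $h^{-1}(t)$, and the connected set $\{h'<t-w\}$ stays on the side of $a$.

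Apply this to $f_k,f_l$ in both orders, using the vertex $a'$ and $t\in(c-2w,c-w)$. It shows that $f_k(p_l)$, $f_k(q_l)$ and $f_l(q_k)$ are at least $c-3w$. Then apply it to $g_k,g_l$, using the vertex $p_k$ and $t\in(c-4w,c-3w)$. It gives $g_l(q_k)\ge c-5w$. Hence $y_k\ge c-5w$ at $p_l$ and $q_l$, and symmetrically.

Finally, take a generic $t\in(0,w)$ where $u_l$ does not cross $u_k$, and put $y'=f_k+u_k\wedge t$. Then $\|y'-y_k\|^2\le w$ and $\|y'\|^2\le c+2w$. If $t\ge u_k(q_k)$, then $\langle y',y_l\rangle=y_l(q_k)$. Otherwise $\langle y',y_l\rangle$ is the mean of $y_l$ on $u_k^{-1}(t)$. On this set either $u_l<w$ throughout or $u_l>-w$ throughout. So $y_l\ge g_l-w$ or $y_l\ge f_l-w$ there, and the mean is at least $\min(y'(p_l),y'(q_l))-w$. In all cases $\langle y',y_l\rangle\ge c-6w$. Therefore $\|y'-y_l\|^2\le15w$.
\end{proof}

\section{A modified norm}\label{s:norm}

We will only be able to control the energy of $u_{pq}$ near vertices $a$ for which $c(a;p,q)$ is not too large. We therefore change the norm so that the remaining energy hardly counts.

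\begin{lemma}\label{perc}
For $0<\sigma\le1$ there is a $G$-invariant random set of \emph{closed} edges, containing each edge with probability at most $C\sigma$, with the following property. For $f=u_{ap}$ and $t<f(p)$, the open cluster of $a$ meets $\{f\ge t\}$ with probability at most $Ce^{-\sigma^2t/8}$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the standard Gaussian field of the Hilbert space $D(X)$, with $\Phi(1)=0$. On each edge it is a linear function plus a Brownian bridge. Let $U$ be independent and uniform in $[0,1]$. Close the edges on which $\sigma\Phi+U$ takes an integer value. The law is invariant and has the stated density. On the open cluster of $a$ we have $|\Phi-\Phi(a)|\le1/\sigma$.

Assume $t>1$, and let $\nu=\int_{t-1}^t\mu_s\,ds$ be an average of level measures of $f$. The Gaussian variable $Z=\nu(\Phi)-\Phi(a)$ has variance in $[t-1,t]$. Subdivide the edges of a large ball finely. Starting at $a$, reveal $\Phi-\Phi(a)$ one point at a time, at the neighbours of revealed points where its absolute value is at most $1/\sigma$. Let $Z_i$ be the conditional mean of $Z$ after $i$ steps, and $V_i$ the decrease of its conditional variance so far. The increments are conditionally Gaussian, so $\cos(\sigma Z_i/2)\,e^{\sigma^2V_i/8}$ is a bounded martingale.

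The number $Z_i$ is the $\nu$-mean of the least energy extension of the revealed values. Thus $|Z_i|\le2/\sigma$, outside an event whose probability tends to zero with the mesh. If an open path in the ball joins $a$ to $\{f\ge t\}$, then all its vertices are revealed. By \eqref{LA}, a function $F$ vanishing on them has $|\nu(F)|\le C\|F\|$. So in that case the final $V_i$ is at least $t-C$. Since $\cos1>1/2$, this case has probability at most $2e^{-\sigma^2(t-C)/8}$. Now let the ball grow.
\end{proof}

\begin{proposition}\label{norm}
There is an equivariant operator $0\le A\le1$ on $\ell^2(E)$ with $\tau|\log A|<\infty$ and the following property, where $|z|_A^2=\langle Az,z\rangle$ for $z\in K(X)$. For each $w$ there is a bounded non-increasing function $\psi(c)=O(c^{-2})$ such that every potential $u=u_{pq}$ and every interval of levels $I=[s,t]$ satisfy
\[
|\mu_s-\mu_t|_A^2\le4w+\lambda(I).
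\]
Here $\lambda(I)=\sum_e\lambda_e(I)$ and $\lambda_e(I)=\psi(c(e^-;p,q))\int_e|u_I'|^2$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{perc} with $\sigma=2^{-j}$. Call an edge \emph{wired} if it is closed or shares a cell with a closed edge. Let $P$ be the projection to $K(X)$, and $P_j$ the projection to those elements of $K(X)$ which vanish on all wired edges. Counting dimensions over the crossed product gives $\tau(P-\mathbb EP_j)\le C2^{-j}$. Put
\[
A=(1-P)+\sum_{j\ge1}16^{-j}\,\mathbb EP_j.
\]
The spectral subspace of $A$ below $16^{-j}/2$ has dimension at most $C2^{-j}$. So $\tau|\log A|<\infty$.

Choose $L$ large in terms of $w$. Let $a$ be a vertex with $c=c(a;p,q)>L$, and put $f=u_{ap}$. By \eqref{LA} there is a level $t_a\in(c-L,c)$ of $f$ on which the truncation of $u$ to $[u(a)-w,u(a)+w]$ has oscillation less than $w$. Both $p$ and $q$ lie above this level. Hence $|u-u(a)|<w$ on $\{f<t_a\}$.

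Call $a$ \emph{shielded} if $c>L$ and its open cluster lies in $\{f<t_a\}$. In that case remove the cluster from $X$, and let $Z(a)$ be the complement of the component containing $p$. Then $Z(a)\subset\{f<t_a\}$. Any two of these sets are nested or disjoint. The set $Z(a)$ and its complement are connected, and all edges between them are closed. As in Lemma \ref{basic}(2), these edges are connected through cells. So a function $F$ in the range of $P_j$ takes a single value $F_0$ on them. Testing $u$ against $(F-F_0)\mathbf 1_{Z(a)}$ shows that the edges inside $Z(a)$ contribute zero to $\langle u,F\rangle$.

In $\mu_t(F)-\mu_s(F)=\langle u_I,F\rangle$ we may therefore omit the wired edges and all $Z(a)$ with $u(Z(a))\subset I$. On a remaining edge which contributes and has a shielded initial vertex, $u$ stays within $2w$ of $s$ or $t$. The energy of $u_I$ on such edges is at most $4w$. Cauchy--Schwarz and averaging give the claim with
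\[
\psi(c)=\sum_j16^{-j}\min\bigl(1,Ce^{-4^{-j}(c-L)/8}\bigr).\qedhere
\]
\end{proof}

\section{The volume estimate}\label{s:vol}

\begin{proposition}\label{vol}
For all $w,v>0$ there is $\kappa>0$ with the following property. Let $e$ be an edge and $a=e^-$. Suppose that $|du_{p_kq_k}(e)|\le\kappa$ for all $k$, and that the points $y(a;p_k,q_k)\in\HH(X)$ have mutual distances at least $5\sqrt w$. Then
\[
\sum_k|du_{p_kq_k}(e)|^2\,\psi(c(a;p_k,q_k))\le v .
\]
\end{proposition}

\begin{proof}
For a radius $R\ge1$ put $\pi(a')=\kappa^2$ on $B(a,R)$, and $\pi(a')=w^{-1}\sum_{e'\ni a'}u_e^*(e')^2$ elsewhere. Consider one pair $(p,q)$, and write $f=u_{ap}$ and $c=f(q)$. We claim that
\[
|du_{pq}(e)|^2\le\sum_{f(a')\ge c-w}\pi(a').
\]
This is clear if the sum includes a vertex of $B(a,R)$. Otherwise every level of $f$ in $J=(c-w,c)$ separates $e$ from $p$ and $q$. On each such level, the oscillation of $u_e$ is at least $|u_e(q)-u_e(p)|=|du_{pq}(e)|$. The claim follows from \eqref{LA}, Cauchy--Schwarz and $\|f_J\|^2\le w$.

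By Proposition \ref{count}, a given $a'$ is used by fewer than $M$ pairs with $c\in[iw,(i+1)w]$. So the sum to be estimated is at most $M\sum_{i\ge0}\psi(iw)\sum_{a'}\pi(a')$. Take $R$ large and then $\kappa$ small.
\end{proof}

\section{The finite models}\label{s:fin}

From now on $G$ is sofic. So there are finite sets $V_n$, indexed by their cardinalities $n\to\infty$, with actions of the free group on our generators. For each radius, all but $o(n)$ of the labelled balls in $V_n$ agree with that of $X$.

A graph with a free cocompact $G$-action has a finite model with one copy of $V_n$ for each orbit of vertices or edges. In the same way the edge set $E$ of a network has a model $E_n$, and a finitely supported $z\in\R^E$ has copies $z^v\in\R^{E_n}$ for $v\in V_n$. Let $R_n$ be the span of the copies of the cells. We use the approximation theorem of Elek and Szab\'o \cite{ES}: for a matrix over $\Z G$, the kernel dimensions of its models, divided by $n$, converge to its von Neumann kernel dimension.

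\begin{lemma}\label{lattice}
Given a network, $\delta>0$ and $C_1$, there is $r>0$ with the following property. Give $\R^{E_n}$ the norm of a positive matrix $Q_n$ with $\operatorname{Tr}|\log Q_n|\le C_1n$. Then there is a subspace $W_n\supset R_n$ with $\dim W_n/R_n\le\delta n$ for which the following holds.

Let $Y$ be a finite graph with an integral vector $z(e)$ for each edge and a real vector $\phi(x)$ for each vertex. Suppose that each $z(e)+\phi(e^+)-\phi(e^-)$ has length at most $r$ modulo $W_n$. Suppose also that every vertex is within two steps of a set of $m$ vertices. Then $z$ maps the cycles of $Y$ to a space of dimension at most $m$ modulo $W_n$.
\end{lemma}

\begin{proof}
Choose a rational subspace $W_n\supset R_n$ minimizing
\[
\log\operatorname{covol}(W_n\cap\Z^{E_n})+L\dim W_n .
\]
In the standard norm, every integral lattice has covolume at least one, and the lattice in $R_n$ has covolume at most $C^n$ by Hadamard's inequality. Passing to $Q_n$ changes covolumes by a factor of at most $e^{C_1n}$. Thus $\dim W_n/R_n\le\delta n$ for a suitable $L=L(\delta,C_1)$. By minimality, any $k$ integral vectors which are independent modulo $W_n$ span volume at least $e^{-Lk}$ in the quotient. Put $r=e^{-L}/15$.

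Move each vertex of $Y$ along at most two edges to the given set. This reduces us to a graph with $m$ vertices and edge lengths at most $5r$. Suppose that $k>m$ fundamental cycles of a spanning forest have independent images. They lie in a subgraph with at most $2k$ edges. The squared covolume of its cycle lattice is the number of its spanning forests, which is at most $4^k$. On cycles, $z$ agrees with a linear map sending every edge to a vector of length at most $5r$. That map has Jacobian at most $(50r^2)^{k/2}$ on a $k$-dimensional subspace. The images therefore span volume at most $(200r^2)^{k/2}<e^{-Lk}$, a contradiction.
\end{proof}

We will use the following elementary fact. If each vertex in a set has $N$ distinct neighbours, then a random choice gives a set of vertices of proportion at most $(1+\log N)/N$ which contains, or is adjacent to, each of them.

A point $y$ of an isometric $G$-space is \emph{recurrent} if for every $\eta>0$ infinitely many $g\in G$ move it by less than $\eta$.

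\begin{proposition}\label{gap}
For every network $\G$ and $\delta>0$ there are $r>0$ and a closed invariant subspace $K'\subset K(\G)$ of codimension at most $\delta$ with the following property. Let $\HH'$ be the quotient of $\HH(\G)$ obtained by restricting functionals to $K'$. Then distinct recurrent points of $\HH'$ have distance at least $r$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lattice} with $Q_n=1$. Taking limits along an ultrafilter, put
\[
\|z\|_*^2=\lim\frac1n\sum_{v\in V_n}\dist(z^v,W_n)^2 .
\]
This extends to an invariant form on $\ell^2(E)$. It is given by a positive contraction of trace $\lim\dim(W_n^\perp)/n\ge\dim_GK(\G)-\delta$. Its null space $S$ contains the cells. Put $K'=S^\perp$. If a finitely supported $z$ has length less than $b$ modulo $S$, then all but $o(n)$ of its copies have length less than $b$ modulo $W_n$. This follows by approximating elements of $S$ with finitely supported vectors.

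Let $y,y'$ be recurrent with $\|y-y'\|<r$, and let $\eta$ be small. Choose finitely supported $\phi,\phi'$ such that $1+\phi$ and $1+\phi'$ are within $\eta$ of $y$ and $y'$. Put $z=\phi'-\phi$. Each of the two new points is moved less than $3\eta$ by as many group elements as we like. Hence, for any $\theta>0$, their copies in the finite model can be moved along edges of length less than $3\eta$ into a set of $\theta n$ copies.

This changes all but $o(n)$ of the vectors $z^v$ by at most $6\eta$ modulo $W_n$, and turns them into the edges of a graph with $\theta n$ vertices. By Lemma \ref{lattice}, the changed vectors span at most $2\theta n$ dimensions modulo $W_n$. The matrix with columns $z^v$ has norm at most $\|z\|_{\ell^1}$. Projecting to that span and to its complement gives
\[
\|z\|_*^2\le2\theta\|z\|_{\ell^1}^2+36\eta^2 .
\]
Let $\theta\to0$ and then $\eta\to0$. We get $\|y-y'\|_*=0$, so $y=y'$.
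\end{proof}

\section{Coning off the thin currents}\label{s:pass}

From now on $d$ is the metric of $\overline X$, and $d^\G$ that of another network. For distinct $p,q\in G$ consider the finite set
\[
H(p,q)=\{x\in G\mid d_x(p,q)\ge\eps\}.
\]

\begin{proposition}\label{thin}
For every $\delta>0$ there are $\eps>0$, an integer $k$ and a hull system $\Theta_1$ such that
\begin{enumerate}
\item $\dim_GK(X(\Theta_1))\ge\dim_GK(X)-3\delta$;
\item each $H(p,q)$ has an enumeration $p=x_0,\dots,x_m=q$ in which consecutive terms are \emph{linked}. This means that they have distance at most $k$, or are adjacent to the same cone vertex of $X(\Theta_1)$.
\end{enumerate}
\end{proposition}

The proof occupies this section. Let $N$ be the number of edge orbits of $X$. We choose the constants in the following order.
\begin{itemize}
\item Take $r$ from Lemma \ref{lattice} with $C_1=\tau|\log A|+N+1$, and $w$ with $12\sqrt w<r$.
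\item Take $\kappa\le w$ from Proposition \ref{vol} with $v=\delta w/2N$.
\item Take $\eps<\eps_0/4$ such that $d_x(p,q)\le4\eps$ implies $|du_{pq}|\le\kappa$ on the edges at $x$.
\item Put $\alpha=\eps/10$ and $\ell_0=\ell(\alpha)$.
\end{itemize}
Let $s(x,q)$ be the maximum of $u_{xq}$ on $B(x,\ell_0+1)$. The \emph{exit point} $y(x,q)$ is the level measure of $u_{xq}$ at this level.

\begin{lemma}\label{exit}
The map $q\mapsto y(1,q)$ is uniformly continuous from $(G,d)$ to the norm topology. If $|x,x'|$ is large, then $u_{xx'}\ge s(x,x')-w$ on $B(x',\ell_0+1)$.
\end{lemma}

\begin{proof}
We have $y(1,q)=y(a;1,q)$ for some $a\in B(1,\ell_0+1)$. Proposition \ref{count}, with $a'=1$ and arbitrarily small parameter, shows that these points form a precompact set. Their representing functions $u_{1q}\wedge s(1,q)$ depend continuously on $q\in\overline X$ at each point. This proves the first claim.

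Let $x=1$, $x'\to\infty$ and $z\in B(x',\ell_0+1)$. Then $d(z,x')\to0$. So $F=u_{1x'}\wedge s(1,x')-u_{1z}\wedge s(1,z)$ tends to zero in norm, and $s(1,x')-s(1,z)\to0$. We may assume $s(1,x')>w$. By Lemma \ref{basic}, both the mean and the oscillation of $F$ are $o(1)$ on some level of $u_{1z}$ within $w/2$ below $s(1,z)$. On that level $u_{1x'}>s(1,x')-w$. Connectedness of sublevel sets gives the claim at $z$.
\end{proof}

Choose $\beta<\alpha$ such that $d(q,q')<5\beta$ implies $\|y(1,q)-y(1,q')\|\le\sqrt w$. We also require that the $\beta$-ball about each point of $B(1,\ell_0)$ contains no other point. Partition $\overline X$ into finitely many sets $T$ of diameter less than $\beta$. Fix $\ell_1\ge\ell(\beta)+2\ell_0$, large in terms of all previous choices.

\begin{definition}
A pair $(x,x')$ is \emph{long} if $|x,x'|\ge\ell_1$. It is a \emph{passage} if, in addition, $d_z(x,x')\le4\eps$ for all $z\notin B(x,\ell_0)\cup B(x',\ell_0)$.

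Define a graph $\Theta_\infty$ by joining $(x,T)$ to $(x',T')$ whenever $(x,x')$ is a passage, $x^{-1}x'$ is within $2\beta$ of $T$, and $x'^{-1}x$ is within $2\beta$ of $T'$. Isolated vertices are omitted. The hull system $\Theta$ has the same vertices, with $\iota(x,T)=x$. It joins two of them if they lie in one component of $\Theta_\infty$ and their word distance is at most $k$. Here $k$ is large in terms of $\ell_1$.
\end{definition}

There are finitely many $T$. So, as $\ell_1$ is large, every vertex of $\Theta_\infty$ has infinitely many neighbours. We obtain $\Theta_1$ from $\Theta$ by discarding the finite hulls, and attaching to each remaining vertex $v$ pendant vertices over all points of $B(\iota(v),\ell_0)$. This creates no cycles.

\begin{proof}[Proof of Proposition \ref{thin}(1)]
Give the vertex $(x,T)$ the point $x\cdot y(1,q_T)\in\HH(X)$, where $q_T\in G$ is a fixed element within $2\beta$ of $T$. Select finitely many orbits of edges of $\Theta_\infty$. Take enough of them to connect the ends of every edge of $\Theta$, and to give each vertex as many neighbours as needed below.

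Consider a selected edge with passage $(x,x')$. Let $s_1,s_2$ be the levels of $u_{xx'}$ belonging to the two exit points. By Lemma \ref{exit}, $s_2\ge s_1-w$. If $s_2<s_1$ or $\lambda([s_1,s_2])<w$, keep the edge. Otherwise cover $[s_1,s_2]$ by a finite chain of subintervals $I$ with $\lambda(I)=w$, and subdivide the edge with one vertex for each $I$. Give that vertex a point of the arc $\{\mu_t\}_{t\in I}$. This arc has $A$-diameter at most $\sqrt{5w}$ by Proposition \ref{norm}.

For each interval choose a finite set $E(I)$ of edges of $X$ with $\lambda_e(I)>0$, carrying at least half of $\lambda(I)$. All choices are equivariant. Say that two intervals \emph{conflict} if their sets $E(I)$ meet and their arcs come within $7\sqrt w$ in $\HH(X)$. Join conflicting intervals by an edge. We obtain a free cocompact $G$-graph $Y$ whose adjacent points have $A$-distance at most $12\sqrt w<r$.

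An edge $e\in E(I)$ starts outside the two $\ell_0$-balls of its passage, so $|du_{xx'}(e)|\le\kappa$. In particular $y(e^-;x,x')$ is within $\sqrt w$ of the arc of $I$. By Proposition \ref{vol}, a family of intervals without conflicts satisfies $\sum_{I:\,e\in E(I)}\lambda_e(I)\le v$ for each $e$. This local inequality passes to the finite model $Y_n$, outside $o(n)$ edges. Summing it, we see that a maximal family without conflicts in $Y_n$ has at most $\delta n+o(n)$ members.

Each interval is within one step of this family. Each other vertex is adjacent to an interval, or has many neighbours among the vertices of type $(x,T)$. So all vertices of $Y_n$ are within two steps of a set of size $2\delta n+o(n)$.

Approximate the point of each vertex of $Y$ by a group element plus a finitely supported vector $\phi$. Give each edge a path $z(e)$ between these group elements. After adding finite cycles, the vectors $z(e)+\phi(e^+)-\phi(e^-)$ have $A$-length less than $r$. They form finitely many orbits. By Kaplansky density, the same bound holds for a form $Q=T_0^*T_0+\theta$, where $\theta>0$ is small and $T_0$ is a contraction over $\R G$ close to $A^{1/2}$. We can arrange that $\tau|\log Q|<C_1$.

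Apply Lemma \ref{lattice} to the models $Q_n$, omitting $o(n)$ exceptional edges. The cycles of $Y_n$ span at most $3\delta n+o(n)$ dimensions modulo $R_n$. Hence so do the cycles of the model of $\Theta_1$.

Finally, $K(X(\Theta_1))$ is the space of pairs $(dF,\varphi)$ with $F\in K(X)$ and $\varphi$ an $\ell^2$-function on the vertices of $\Theta_1$, such that $d\varphi=d(F\circ\iota)$. This is the kernel of an integral matrix. In its model, every vector orthogonal to $R_n$ and to the cycles above extends to an element of the kernel. The approximation theorem gives (1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{thin}(2)]
Let $x,x'\in H(p,q)$ have distance at least $\ell_0$. Write $x\prec x'$ if $d_x(q,x')<\alpha$ and $d_{x'}(p,x)<\alpha$. By Lemma \ref{conv}, exactly one of $x\prec x'$ and $x'\prec x$ holds. Moreover
\begin{equation}\label{chain}
x_0\prec\dots\prec x_m\quad\Longrightarrow\quad d_{x_0}(x_m,q)<2\alpha .
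\end{equation}
Indeed, induction gives $d_{x_1}(x_m,x_0)>\alpha$, whence $d_{x_0}(x_m,x_1)<\alpha$. Nothing precedes $p$ or follows $q$, so \eqref{chain} shows that $\prec$ has no cycles.

Suppose that $x\prec x'$, that $z$ lies outside their $\ell_0$-balls, and that $d_z(x,x')\ge\alpha$. Lemma \ref{conv} gives first $d_x(x',z)<\alpha$ and then $d_z(p,x)<\alpha$. Symmetrically, $d_z(q,x')<\alpha$. Thus
\begin{equation}\label{between}
d_z(p,q)>d_z(x,x')-2\alpha,\quad\text{and}\quad x\prec z\prec x'\ \text{ if }z\in H(p,q).
\end{equation}

A \emph{list} for $(p,q)$ is a sequence in $H(p,q)$ from $p$ to $q$, possibly with repetitions. It must contain every $x$ with $d_x(p,q)\ge3\eps$, and no later term may be $\prec$ an earlier one. By \eqref{between}, a long consecutive pair $(x,x')$ in a list is a passage. Since $\ell_1\ge\ell(\beta)$, it has $d_x(q,x')<\beta$ and $d_{x'}(p,x)<\beta$. Write $\langle x,q\rangle$ for the vertex $(x,T)$ with $x^{-1}q\in T$. Then $\langle x,q\rangle$ and $\langle x',p\rangle$ are adjacent in $\Theta_\infty$. Let $[x,q]$ be the hull of $\langle x,q\rangle$ in $\Theta$, and form
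\[
\Sigma=\sum_{(x,x')\text{ long and consecutive}}\bigl([x,q]-[x',p]\bigr)
\]
in the free abelian group on the hulls. Terms with $|x,x'|\le k$ vanish. We will show that $\Sigma=0$.

\emph{The sum does not depend on the list.} Any two lists are related by insertions and deletions, since unrelated terms can be swapped by $xy\to xyx\to yx$. So insert $z$ between $x$ and $x'$.
\begin{itemize}
\item If all three pairs are long, then $\langle z,p\rangle,\langle x,q\rangle,\langle x',p\rangle,\langle z,q\rangle$ is a path in $\Theta_\infty$. Hence $[z,p]=[z,q]$.
\item If only $(x,z)$ is not long, then $\langle x,q\rangle$ and $\langle z,q\rangle$ have the common neighbour $\langle x',p\rangle$. Hence $[x,q]=[z,q]$. The case of $(z,x')$ is symmetric.
\item If only $(x,x')$ is not long, then $x\prec z\prec x'$ gives $d_z(x,x')\ge\eps-2\alpha$. This bounds $|x,z|$ in terms of $\ell_1$, so the terms involved vanish.
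\item If two pairs are not long, then all three distances are less than $2\ell_1\le k$.
\end{itemize}

\emph{The sum does not change if $p$ is replaced by a neighbour $p'\ne q$.} Choose a ball $B$ about $p$ outside which $d_x(p,p')<\beta$. Let $H_0$ consist of the $x\notin B$ with $d_x(p,q)\ge2\eps$. On $H_0$ the relations $\prec$ for $p$ and $p'$ agree. Let $H_1\subset H_0$ consist of the elements from which a $\prec$-chain through $H_0$ leads into $B$, for $p$ or for $p'$. By \eqref{chain}, each $x\in H_1$ has $d_x(p,b)\ge\eps$ for some $b\in B$. So $B\cup H_1$ has diameter bounded independently of $\ell_1$, and we may assume it is less than $\ell_1$.

If $q\in B$, then for the same reason there are no long pairs. Otherwise use two lists which begin in $B\cup H_1$ and continue with the same enumeration of $H_0\setminus H_1$. Their later terms agree, because $\langle x',p\rangle$ and $\langle x',p'\rangle$ have a common neighbour in $\Theta_\infty$. The terms at the junction agree for the same reason if both pairs there are long. If only one is long, its term vanishes.

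Moving $p$ until it is adjacent to $q$, we conclude that $\Sigma=0$ always.

Now enumerate all of $H(p,q)$ as a list, and let $(x,x')$ be a long consecutive pair. By \eqref{between}, every $z$ with $d_z(x,x')\ge3\eps$ lies within $\ell_0$ of $x$ or $x'$. These elements form a list for $(x,x')$ in which those near $x$ come first. Indeed, $z'\prec z$ with $z'$ near $x'$ and $z$ near $x$ would give $d_{z'}(x',z)<\beta$, contrary to the choice of $\beta$. This list has at most one long pair. So either $|x,x'|<\ell_1+2\ell_0$, or $\Sigma=0$ says that one hull of $\Theta$ comes within $\ell_0$ of both $x$ and $x'$. Finite hulls have bounded diameter. Increasing the constant $k$ in the statement, we obtain (2).
\end{proof}

\section{Geometric finiteness}\label{s:close}

Fix $\delta,\eps,k,\Theta_1$ as in Proposition \ref{thin}. Coning may create new thin currents. The next estimate, whose weight does not depend on the network, lets us deal with them in advance.

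\begin{lemma}\label{control}
There is a non-negative $\ell^2$-function $\omega$ on the edges of $X$ with the following property. For every network $\G$, every $F\in K(\G)$, every path $\gamma$ in $\G$ between $p,q\in G$ and every $x\in H(p,q)$,
\[
\dist(F(x),F(\gamma))\le\sum_e\omega(x^{-1}e)|dF(e)|+\sum_{e\in E_\gamma}\omega(x^{-1}e)F^*(e).
\]
Here $E_\gamma$ consists of the edges of $X$ lying in a cell through a cone vertex of $\gamma$.
\end{lemma}

\begin{proof}
Let $x=1$. Some edge $e_0$ from a fixed finite set has $|u_{e_0}(p)-u_{e_0}(q)|\ge\eps/2$, with the potential taken in $X$. Replace each visit of $\gamma$ to a cone vertex by a path along its hull. The resulting path in $X$ meets every level set of $u_{e_0}$ between its values at $p$ and $q$. So does $e_0$. A meeting point either lies on $\gamma$, or lies on an edge $e\in E_\gamma$, where $F$ is within $F^*(e)$ of $F(\gamma)$. Apply Lemma \ref{basic}(2) in $X$ and average over the levels. Then add the variation of $F$ along a fixed path from $1$ to $e_0$.
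\end{proof}

Together with Lemma \ref{paths}, this gives
\begin{equation}\label{far}
p_n,q_n\to\xi\text{ in }\overline\G,\quad x_n\in H(p_n,q_n),\quad x_n\to\infty\quad\Longrightarrow\quad x_n\to\xi .
\end{equation}

Apply Proposition \ref{gap} to $X(\Theta_1)$, obtaining $K'$ and $\HH'$. The set $\mathcal C=\{1+\phi\mid|\phi|\le\omega\}$ is compact, so its image in $\HH'$ contains only finitely many recurrent points. Let $\mathcal Y\subset\HH'$ consist of these points and the images of the cone vertices adjacent to $1$.

Non-zero vectors in a multiple of the regular representation have finite stabilizers. So there is $k_1\ge k$ with the following property:
\begin{quote}
$(*)$ If $x,x'$ are adjacent to a cone vertex $\zeta$ of $X(\Theta_1)$ and $|x,x'|>k_1$, then $x\mathcal Y\cap x'\mathcal Y$ consists of the image of $\zeta$ alone.
\end{quote}
We also take $k_1$ at least the word length of every edge of $\Theta_1$. Let $\Theta_2$ have the vertices $(x,y)$ with $y\in x\mathcal Y$, with an edge from $(x,y)$ to $(x',y)$ if $|x,x'|\le k_1$. From now on
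\[
\G=X(\Theta_1\sqcup\Theta_2).
\]
Let $F\in K'$ be the projection of a finitely supported vector. Its matrix coefficients with any $\ell^2$-vector are square summable. So $F$ extends to $K(\G)$ by giving the cone over $(x,y)$ the value $y(F)$. Such $F$ are dense in $K'$, and therefore
\begin{equation}\label{dim}
\dim_GK(\G)\ge1+\bb_1(G)-4\delta .
\end{equation}

Let $\rho_x(\xi)$ be the word distance from $x$ to the set of neighbours of cone vertices which represent $\xi\in\partial\G$. It is infinite if $\xi$ is not a cone point. If $x_n\to\infty$ and $\rho_{x_n}(\zeta_n)$ is bounded, then $d^\G(x_n,\zeta_n)\to0$.

\begin{definition}
Let $\Lambda\subset\partial\G$ be the set of common limits $\xi$ of sequences $p_n,q_n\in G$ with $1\in H(p_n,q_n)$. We call $\xi$ \emph{free} if some such sequences are joined by paths $\gamma_n\to\xi$ which visit any given cone vertex for only finitely many $n$.
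\end{definition}

Given $\xi\in\Lambda$, follow the enumeration of $H(p_n,q_n)$ from $1$ onwards and pass to a diagonal subsequence. This gives a \emph{ray} $1=x_0,x_1,\dots$ of distinct, consecutively linked elements with $\xi\in x_i\Lambda$. By \eqref{far} there are two possibilities. Either the ray is infinite and converges to $\xi$, or it ends at a neighbour of a cone vertex of $X(\Theta_1)$ which represents $\xi$.

\begin{lemma}\label{free}
A free point $\xi$ has $\rho_1(\xi)=0$.
\end{lemma}

\begin{proof}
Form the ray from sequences as in the definition of a free point. Apply Lemma \ref{control} to linear combinations of potentials. Its second term disappears in the limit. By Hahn--Banach, evaluation at $\xi$ is a point of $x_i\mathcal C\subset\HH(\G)$, for every $i$. By the extension property above, all these representations define the same point $y\in\HH'$.

If the ray is infinite, then $y$ is recurrent because all $x_i^{-1}y$ lie in a compact set. If the ray is finite, then $y$ is the image of a cone vertex and has infinite stabilizer. So all $(x_i,y)$ are vertices of $\Theta_2$. They lie in one hull: a step longer than $k_1$ can, by $(*)$, be replaced by a path along a hull of $\Theta_1$. This hull is infinite, and contains a sequence converging to $\xi$. So its cone vertex represents $\xi$.
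\end{proof}

\begin{lemma}\label{finite}
The set $\Lambda$ is a finite set of cone points.
\end{lemma}

\begin{proof}
Paths converging to $\xi$ eventually avoid each cone vertex which does not represent $\xi$. So Lemma \ref{control} shows that every $\xi\in\Lambda$ defines a point of $\HH(\G)$, whose distance from $\mathcal C$ tends to zero as $\rho_1(\xi)\to\infty$. A sequence in $\Lambda$ with $\rho_1\to\infty$ therefore has a subsequence converging in norm, and the limit is free. By Lemma \ref{free} we obtain:
\begin{quote}
(a) For each $\theta>0$, a point $\xi\in x\Lambda$ with $\rho_x(\xi)$ large enough is within $\theta$, in norm, of a point with $\rho_x=0$.
\end{quote}
We also have a separation property:
\begin{quote}
(b) For each $m$ there is $\theta_m>0$ such that distinct $\zeta,\zeta'$ have norm distance at least $\theta_m$ whenever $\rho_x(\zeta),\rho_{x'}(\zeta')\le m$ for linked $x,x'$.
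\end{quote}
For bounded $|x,x'|$ there are only finitely many configurations. Otherwise let $\zeta_0$ be the linking cone vertex. The vectors $x^{-1}(\zeta-\zeta_0)$ and $x'^{-1}(\zeta'-\zeta_0)$ lie in a finite set and are not both zero. As $|x,x'|\to\infty$, the inner product of $\zeta-\zeta_0$ and $\zeta'-\zeta_0$ tends to zero. This proves (b).

Let $m$ be a threshold in (a) for $\theta=\theta_0/3$. If $\rho_1$ is not bounded on $\Lambda$, we find $\xi\in\Lambda$ and $\zeta$ with
\[
\rho_1(\xi)>m,\qquad\rho_1(\zeta)=0,\qquad0<\|\xi-\zeta\|<\min(\theta_0/3,\theta_m).
\]
Follow a ray for $\xi$. If $\rho_{x_i}(\zeta)=0$, then (b) gives $\rho_{x_{i+1}}(\xi)>m$. Then (a) and (b) give $\rho_{x_{i+1}}(\zeta)=0$. So the ray never reaches a point with $\rho(\xi)=0$, and is infinite. It converges to both $\xi$ and $\zeta$, a contradiction.
\end{proof}

\begin{proposition}\label{gf}
The group $G$ acts cocompactly on pairs of distinct points of $\partial\G$. Every point of $\partial\G$ is a conical limit point or a cone point.
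\end{proposition}

\begin{proof}
For a small $\theta>0$, call $x\in H(p,q)$ \emph{light} if $d^\G_x(p,q)<3\theta$. Let $\zeta(x)$ then be the point of $x\Lambda$ nearest to $p$ in $d^\G_x$. By compactness, this distance tends to zero with $\theta$.

Let $x'\in H(p,q)$ be linked to a light element $x$. If $\theta$ is small and $|x,x'|$ exceeds some $k_2$, then $\zeta(x)$ is the linking cone point. For otherwise translate $x$ to $1$ and pass to a limit with $\theta\to0$ and $x'\to\infty$; by \eqref{far}, the common limit of $p$ and $q$ is that cone point. If $x'$ is light too and $|x,x'|\le k_2$, then $\zeta(x)=\zeta(x')$ for small $\theta$, because $\Lambda$ is finite. Consequently:
\begin{quote}
$(**)$ If two terms $a,b$ of the enumeration of $H(p,q)$ have only light terms between them, then $|a,b|\le k$, or $\rho_a(\zeta)$ and $\rho_b(\zeta)$ are uniformly bounded for some $\zeta$.
\end{quote}

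Suppose that distinct $\xi,\eta\in\partial\G$ satisfy $d^\G_x(\xi,\eta)<\theta$ for all $x$. Take $p_n\to\xi$ and $q_n\to\eta$ in $G$. An element of $H(p_n,q_n)$ which is not light has $d^\G_x(p_n,\xi)\ge\theta$ or $d^\G_x(q_n,\eta)\ge\theta$. Elements of the first kind leave every finite set, and converge to $\xi$ by Lemma \ref{conv}. Those of the second kind converge to $\eta$. The enumeration starts with the first kind and ends with the second. So $(**)$ applies to sequences $a_n\to\xi$ and $b_n\to\eta$. This forces $\xi=\eta$, and the first claim follows.

If $d^\G_x(1,\eta)\ge\theta$ for infinitely many $x$, then these $x$ converge to $\eta$ by Lemma \ref{conv}, and exhibit $\eta$ as a conical point. Otherwise repeat the argument with $p_n=1$. Now the $a_n$ stay in a finite set. Hence so do the cone points given by $(**)$, and they converge to $\eta$.
\end{proof}

\section{Calculation of the relative $L^2$-Betti numbers}\label{s:calc}

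Assume that $4\delta<\bb_1(G)$. Then $\partial\G$ has more than two points. Indeed, a limit set with two points would make $G$ virtually cyclic. With one point, truncation would approximate every potential by finitely supported functions plus constants, contradicting \eqref{dim}.

A non-elementary convergence action which is cocompact on pairs is geometrically finite, and its parabolic subgroups are finitely generated if $G$ is \cite{Ge}. By \cite{Ya}, $G$ is then hyperbolic relative to a finite set $\PP$ of representatives of the maximal parabolic subgroups, with Bowditch boundary $\partial\G$. Parabolic points are not conical \cite{Tu}. So they are cone points, by Proposition \ref{gf}.

Attach combinatorial horoballs to $X$ along the cosets of $\PP$. The result is a locally finite hyperbolic graph with boundary $\partial\G$, in which sufficiently deep horoballs are convex \cite{GM}. Let $Y$ be its Rips complex for a large parameter, and $Y_m$ the subcomplex spanned by the vertices of depth at least $m$. For large $m$, the complex $Y$ and the components of $Y_m$ are contractible. Thus $C_*(Y,Y_m)$ is a finite complex of finitely generated projective $\R G$-modules which computes the homology of $(G,\PP)$. Increasing $m$ gives a chain homotopy equivalence. Its Euler characteristic is
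\begin{equation}\label{chi}
\chi(G,\PP)=\sum_\sigma\frac{(-1)^{\dim\sigma}}{|G_\sigma|},
\end{equation}
summed over the finitely many orbits of simplices outside $Y_m$. The stabilizers $G_\sigma$ are finite.

\begin{theorem}\label{calc}
We have $\bb_k(G,\PP)=0$ for $k\ne1$, and
\[
-\chi(G,\PP)=\bb_1(G,\PP)\ge\bb_1(G)-4\delta .
\]
\end{theorem}

\begin{proof}
Define $j\colon Y^0\to\overline\G$ to be the identity on $G$, and to send each deeper vertex to the parabolic point of its horoball. It extends continuously by the identity on the boundary. Indeed, in both compactifications the limit of a sequence in $G$ is its attracting point, and the visual diameters of distinct horoballs tend to zero.

Apart from edges collapsed by $j$, the edges of $Y$ form finitely many orbits. Their images are joined by paths in $\G$. Hence $d(F\circ j)$ is a relative $\ell^2$-cocycle for each $F\in K(\G)$. If $\PP\neq\emptyset$, the relative coboundary in degree zero has closed range, and this cocycle is trivial only if $F|_G$ is a constant plus an $\ell^2$-function. So \eqref{dim} gives $\bb_1(G,\PP)\ge\bb_1(G)-4\delta$. For $\PP=\emptyset$ this is obvious. Also $\bb_0(G,\PP)=0$.

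Let $c$ be a finitely supported relative cocycle of degree $k\ge2$. In the usual contraction of a Rips complex, vertices move along geodesics to a base point \cite[III.$\Gamma$.3.23]{BH}. So, by induction on dimension, every tuple of vertices has a filling in $Y$ near the geodesics between its entries, compatible with faces and equal to the simplex itself on $Y$. Evaluating $c$ on these fillings extends it to an alternating cocycle $\tilde c$ on all tuples. It vanishes on tuples whose Gromov products at $1$ are all large.

Cover the boundary by finitely many small open sets $O_i\subset Y^0\cup\partial\G$, and choose vertices $p_i\in O_i$. Choose functions $\varphi_i\colon\overline\G\to[0,1]$, each Lipschitz in finitely many potentials. We require that the support of $\varphi_i$ meets the boundary inside $O_i$, and that near every boundary point some $\varphi_i$ equals one. Let $U_i$ be independent and uniform in $[0,1]$. Put $\pi(v)=p_i$ for the first $i$ with $\varphi_i(jv)>U_i$, and $\pi(v)=1$ if there is none.

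Outside a fixed finite set, $v$ and $\pi(v)$ have large Gromov product. The prism formula therefore gives
\[
c=dh+\pi^*\tilde c=d(h+\pi^*b),\qquad b=\tilde c(1,\cdot,\dots,\cdot),
\]
where $h$ is bounded and supported in a fixed finite set. The $(k-1)$-cochain $\pi^*b$ is bounded too. It vanishes on a simplex unless $\pi$ takes $k$ distinct values there. In particular $h+\pi^*b$ vanishes on $Y_{m'}$ for some fixed $m'$.

For a simplex $\sigma$ let $o(\sigma)=\sum_i\osc(\varphi_i\circ j;\sigma)$. The $\varphi_i$ have finite energy, so $\sum_\sigma o(\sigma)^2<\infty$. If $\pi$ takes two values on $\sigma$, then some $U_i$ lies between the extreme values of $\varphi_i\circ j$ there. If it takes three values, this happens for two indices. These events have probability at most $o(\sigma)$ and $o(\sigma)^2$. Thus for $k\ge3$ the primitive $h+\pi^*b$ is almost surely finitely supported. For $k=2$ its expectation is square summable. By the chain homotopy equivalence, $c$ has primitives of the same kind relative to $Y_m$.

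The finitely supported relative cochains therefore form a finite complex of projective modules which is exact above degree two. It splits there, so that the $2$-cocycles are a finitely generated direct summand and there is no $L^2$-cohomology in higher degrees. These cocycles are dense in the $\ell^2$-cocycles of degree two, and each of them is an $\ell^2$-coboundary. Hence $\bb_k(G,\PP)=0$ for all $k\ge2$. The Euler--Poincar\'e formula completes the proof.
\end{proof}

\section{Finitely presented groups and $4$-manifolds}

\begin{theorem}\label{structure}
Let $G$ be a finitely presented sofic group, and let $0<\delta<\bb_1(G)$. Then $G$ is hyperbolic relative to a finite, possibly empty, family $\PP$ of infinite, finitely generated, proper subgroups such that
\[
\bb_1(G)+\chi(G,\PP)=\sum_{P\in\PP}\bb_1(P)\le\delta,\qquad\bb_k(G)=\sum_{P\in\PP}\bb_k(P)\quad(k\ge2).
\]
\end{theorem}

\begin{proof}
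Apply Theorem \ref{calc} with $\delta/4$, and take dimensions in the long exact homology sequence of $(G,\PP)$. The terms in degree zero have dimension zero, because all the groups are infinite.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be a finitely presented sofic group with $\lcm(G)<\infty$. Then
\[
\lcm(G)\cdot\bb_1(G)\in\Z .
\]
If $\bb_1(G)>0$, then $\PP$ in Theorem \ref{structure} can be chosen such that $\bb_1(P)=0$ for all $P\in\PP$ and $\bb_1(G)=-\chi(G,\PP)$.
\end{theorem}

\begin{proof}
We may assume $\bb_1(G)>0$. By \eqref{chi} and Theorem \ref{structure}, this number lies in the closure of $\lcm(G)^{-1}\Z$, hence in that set. For the second claim take $\delta<1/\lcm(G)$.
\end{proof}

\begin{corollary}
Let $M$ be a connected closed $4$-manifold or a connected finite $2$-complex. Suppose that $G=\pi_1(M)$ is sofic and $\lcm(G)<\infty$. Then all $L^2$-Betti numbers of the universal covering of $M$ lie in $\lcm(G)^{-1}\Z$. They are integers if $G$ is torsion-free.
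\end{corollary}

\begin{proof}
We have $\bb_0=1/|G|$, read as zero for infinite $G$, and $\bb_1=\bb_1(G)$. For a $4$-manifold, duality gives $\bb_3=\bb_1$ and $\bb_4=\bb_0$. In both cases $\bb_2$ is then determined by the integer $\chi(M)$.
\end{proof}

\begin{remark}
Residually finite groups are sofic. So the statement about $\dim_{\mathbb Q}H_1(G_i;\mathbb Q)/[G:G_i]$ in the introduction follows from Theorem \ref{main} and L\"uck's approximation theorem \cite{Lu94}.
\end{remark}

\begin{remark}
Two cases of Atiyah's question in dimension four are not settled here. The first is that of non-sofic groups, which exist even among finitely presented torsion-free groups \cite{FF}. We use soficity only through the finite models of Section \ref{s:fin}, but know no substitute for the lower bound on covolumes there.

The second is that of finite subgroups of unbounded order. Theorem \ref{structure} still applies to such sofic groups, and shows that $\bb_1(G)$ is a limit of the rational numbers $-\chi(G,\PP)$. An irrational value would require that, in every one of these structures, some peripheral subgroup has positive first $L^2$-Betti number.
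\end{remark}

\end{document}
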